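\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\6}{\partial}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[The quaternionic Calabi problem]{Existence, uniqueness and partial regularity for the quaternionic Calabi problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quaternionic Monge--Amp\`ere equation has a unique continuous solution on every compact quaternionic Hermitian manifold, and that this solution is smooth outside a closed set of measure zero. This establishes the Alesker--Verbitsky conjecture, in every dimension, up to such a set. We also answer a question of Lejmi and Weber and show that their cohomological criterion for HKT metrics fails in real dimension $12$ and higher.
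\end{abstract}

\maketitle

\section{Introduction}

Let $(M,I,J,K)$ be a hypercomplex manifold of real dimension $4n$, so that $I,J,K$ are integrable complex structures with $IJ=-JI=K$. They are parallel for exactly one torsion-free connection $\nabla$, the Obata connection. One speaks of an $SL(n,\HH)$-manifold when $\nabla$ also preserves a volume form.

A quaternionic Hermitian metric $g$ on $M$ is encoded by the $(2,0)$-form $\Omega=g(J\cdot,\cdot)+\sqrt{-1}\,g(K\cdot,\cdot)$, and it is HKT when $\6\Omega=0$. We call a smooth real function $u$ \textsl{admissible} if $\Omega_u:=\Omega+\6\6_Ju$ is again the form of such a metric. The quaternionic Calabi problem asks, for a given $f\in C^\infty(M)$, for an admissible $\phi$ and a constant $b$ with
\begin{equation}\label{MA}
(\Omega+\6\6_J\phi)^n=e^{f+b}\,\Omega^n.
\end{equation}
S.~Alesker and M.~Verbitsky~\cite{AV} conjectured that \eqref{MA} is solvable on every compact HKT manifold with holomorphically trivial canonical bundle. The quaternionic Bott--Chern class of $\Omega$, in the sense of~\cite{GLV,LW}, would then contain a balanced HKT metric~\cite{V09}.

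The uniform estimate for \eqref{MA} is known in general~\cite{AV,AS,Sr}. Smooth solutions were obtained on flat hyperk\"ahler manifolds by Alesker~\cite{Al}, on hyperk\"ahler manifolds by S.~Dinew and M.~Sroka~\cite{DS}, and on locally conformally hyperk\"ahler manifolds by G.~Gentili and L.~Vezzoni~\cite{GV}. The work closest to ours is that of Gentili, A.~Trusiani and Vezzoni~\cite{GTV}. They found a unique continuous solution when $M$ is HKT with trivial canonical bundle and $\nabla$ is flat, and left the non-flat case open. We remove all three assumptions and prove that the solution is smooth almost everywhere.

\begin{theorem}\label{main}
Let $(M,I,J,K,\Omega)$ be a compact connected quaternionic Hermitian manifold and let $f\in C^\infty(M)$.
\begin{enumerate}
\item Exactly one pair $(\phi,b)\in C^0(M)\times\mathbb R$ with $\max\phi=0$ solves \eqref{MA} in the viscosity sense.
\item The function $\phi$ is a uniform limit of admissible functions $u_j$. For every such sequence, $\Omega_{u_j}^n\to e^{f+b}\Omega^n$ weakly.
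\item There is a closed set $S$ of measure zero such that, on $M\setminus S$, the function $\phi$ is smooth and admissible and solves \eqref{MA} classically.
\end{enumerate}
\end{theorem}

The comparison with complex geometry is as follows.

\medskip
\noindent\begin{minipage}[t]{0.45\textwidth}
The complex equation on a compact Hermitian manifold
\begin{enumerate}
\item has a solution~\cite{Yau,TW},
\item which is unique among continuous solutions~\cite{KN},
\item and which is smooth.
\end{enumerate}
\end{minipage}\hfill
\begin{minipage}[t]{0.5\textwidth}
Equation \eqref{MA} on a compact quaternionic Hermitian manifold
\begin{enumerate}
\item has a solution (Section~\ref{s:exist}),
\item which is unique among continuous solutions (Section~\ref{s:unique}),
\item and which is smooth off a closed null set (Section~\ref{s:reg}).
\end{enumerate}
\end{minipage}
\medskip

\begin{corollary}\label{balanced}
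Let $(M,I,J,K,\Omega)$ be a compact connected HKT manifold with holomorphically trivial canonical bundle. There are a continuous function $\phi$ and a closed null set $S$ such that $\Omega+\6\6_J\phi$ is a balanced HKT metric on $M\setminus S$. For every neighbourhood $U$ of $S$, some smooth HKT metric on $M$ in the class of $\Omega$ coincides with this metric outside $U$.
\end{corollary}

We do not prove that $S$ is empty, so the conjecture in its original smooth form is not settled here.

The obstacle in the quaternionic setting is that the maximum principle bounds the Laplacian of a solution only if the solution stays close to a fixed admissible function. We therefore follow a continuity path only as long as this closeness persists, and make use of both outcomes. If the path reaches its end, it yields smooth local solutions. If it stops earlier, it yields a smooth function whose perturbations touch $\phi$ from below on a set of definite measure, and almost every such contact point is regular.

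Sections~\ref{s:hess} and~\ref{s:visc} contain the identities and the viscosity theory that we need. Section~\ref{s:exist} constructs the solution. The continuity path is studied in Section~\ref{s:small} and used in Section~\ref{s:measure} to compute the Monge--Amp\`ere measure. Sections~\ref{s:unique} and~\ref{s:reg} finish the proof of Theorem~\ref{main}, and Section~\ref{s:bal} treats HKT metrics. The examples in Section~\ref{s:ex} answer the question of M.~Lejmi and P.~Weber~\cite{LW} on the quaternionic Fr\"olicher spectral sequence, and show that their criterion for HKT metrics does not extend to higher dimensions.

\section{The quaternionic Hessian}\label{s:hess}

From now on $M$ is compact and connected. Sums over $p$ or $q$ run through $\{\mathrm{Id},I,J,K\}$. For a symmetric bilinear form $B$ put $B^\HH=\frac14\sum_qB(q\cdot,q\cdot)$, and call $B$ \textsl{Hermitian} if $B=B^\HH$. A Hermitian form $h$ corresponds to the $(2,0)$-form $\Omega[h](Z,W)=2h(JZ,W)$, and $\Omega=\Omega[g]$. We set
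$$\Hs u=(\nabla^2u)^\HH,\qquad h_u=g+\Hs u,\qquad \Delta u=\tr_g\Hs u.$$
The operators $\6$ and $\6_J$ square to zero and anti-commute. We take $\6_J=J\bar\6J^{-1}$, which is minus the operator of~\cite{LW}, so that $\6\6_Ju=\Omega[\Hs u]$.

For $h\geqslant0$ let $\M(h)=(\det_gh)^{1/4n}$. This function is increasing, concave and homogeneous of degree one, and $\Omega[h]^n=\M(h)^n\Omega^n$. Hence \eqref{MA} reads
\begin{equation}\label{eq}
\M(h_\phi)=F,\qquad F:=e^{(f+b)/n}.
\end{equation}

Fix a finite atlas of $I$-holomorphic charts. Balls $B_r(x)$ and Hessians $D^2u$ are taken in these charts. The $I$-invariant parts of $\nabla^2u$ and $D^2u$ agree, so $\Hs u=(D^2u)^\HH$. Concavity of $\det^{1/4n}$ then gives
\begin{equation}\label{convex}
D^2u\geqslant0\quad\Longrightarrow\quad\Hs u\geqslant0\ \text{ and }\ \M(\Hs u)\geqslant c\,(\det D^2u)^{1/4n}.
\end{equation}
The positive constants $c,C$ may change from line to line. We write $|A|$ for the $g$-volume of a set $A$, and $\int\alpha$ for $\int(\alpha/\Omega^n)\,dV_g$ when $\alpha$ is a $(2n,0)$-form.

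The next identities contain no curvature terms. This cancellation was exploited on hyperk\"ahler manifolds in~\cite{DS}.

\begin{lemma}\label{identities}
Let $H=\Hs u$. For all real tangent vectors $X,Y$,
\begin{align}
(\nabla_XH)(Y,Y)&=\sum_q(\nabla_{qY}H)(qY,X),\label{first}\\
\sum_p(\nabla^2_{pX,pX}H)(Y,Y)&=\sum_q(\nabla^2_{qY,qY}H)(X,X).\label{second}
\end{align}
The same holds for every Hermitian form $H$ with $\6\Omega[H]=0$.
\end{lemma}

\begin{proof}
Write $Y=Z+JW$, where $Z$ and $W=-J\bar Z$ have type $(1,0)$. Then
\begin{equation}\label{tensor}
\sum_qqY\otimes qY=2\,(Z\otimes JW+JW\otimes Z-JZ\otimes W-W\otimes JZ).
\end{equation}
Let $\alpha=\Omega[H]$ and let $V$ have type $(1,0)$. We have $(\nabla_VH)(Y,Y)=(\nabla_V\alpha)(W,Z)$, while \eqref{tensor} gives
$$\sum_q(\nabla_{qY}H)(qY,V)=(\nabla_Z\alpha)(W,V)-(\nabla_W\alpha)(Z,V).$$
The two expressions differ by $\6\alpha(Z,W,V)=0$. Taking real parts proves \eqref{first}.

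The curvature $R$ of $\nabla$ has type $(1,1)$ for each of $I,J,K$. Thus $R(V,JW)Z$ is symmetric in $V,W$, and by the Bianchi identity also in $V,Z$. By \eqref{tensor},
$$\sum_qR(V,qY)qY=2R(V,JW)Z-2R(V,JZ)W=0,$$
so $\sum_qR(X,qY)qY=0$ for all real $X,Y$. Differentiating \eqref{first} shows that the left side of \eqref{second} equals $\sum_{p,q}(\nabla^2_{pX,qY}H)(qY,pX)$. The right side is the same expression with $X$ and $Y$ exchanged. Their difference is
$$-\sum_{p,q}\Big(H\big(R(pX,qY)qY,pX\big)+H\big(qY,R(pX,qY)pX\big)\Big)=0.\qedhere$$
\end{proof}

\section{Viscosity solutions}\label{s:visc}

This Section rewrites \eqref{eq} as a Bellman equation and approximates its solutions by smooth subsolutions. Let $F>0$ be smooth. For a Hermitian form $h$, let $\G_F(h)$ be the unique number $s$ such that $h-sg>0$ and $\M(h-sg)=F$. It depends smoothly on $h$ and on the base point. The inequality between arithmetic and geometric means gives
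\begin{equation}\label{bellman}
\G_F(h)=\min_a\big(\tr(ah)-4n\,\M(a)F\big),
\end{equation}
where $a$ runs through the Hermitian forms $a\geqslant0$ of trace one, and forms are viewed as endomorphisms by means of $g$.

\begin{definition}
Let $\theta$ be continuous. A continuous function $v$ is a \textsl{viscosity solution} of $\G_F(\Hs v)=\theta$ if $\G_F(\Hs\chi)\geqslant\theta$ wherever a smooth function $\chi$ locally touches $v$ from above, and $\G_F(\Hs\chi)\leqslant\theta$ wherever $\chi$ locally touches $v$ from below. A viscosity solution of \eqref{MA}, or of \eqref{eq}, is one of $\G_F(\Hs\phi)=-1$.
\end{definition}

In particular, a viscosity solution $\phi$ of \eqref{eq} has the following property:
\begin{equation}\label{super}
\M(h_\chi)\leqslant F\quad\text{at every local minimum of $\phi-\chi$ at which $h_\chi\geqslant0$.}
\end{equation}

We recall two results. Let $\mathcal B$ be an operator on $M$ which locally has the form
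$$\mathcal B[u]=\min_a\big(\tr(\sigma_a\sigma_a^tD^2u)+b_a\cdot Du+f_a\big).$$
Here $a$ ranges over a compact set, the coefficients are continuous in $(a,x)$, and $\sigma_a,b_a$ are smooth in $x$ uniformly in $a$.

\begin{theorem}\label{standard}
Let $\beta>0$.
\begin{enumerate}
\item \cite[Sections 3, 4 and 6]{CIL} Every upper semicontinuous subsolution of $\mathcal B[u]=\beta u$ lies below every lower semicontinuous supersolution. The equation has a unique continuous viscosity solution, and this solution depends continuously on the coefficients in the uniform norm.
\item \cite{Is} A continuous viscosity subsolution satisfies each of the linear inequalities indexed by $a$ in the sense of distributions.
\end{enumerate}
\end{theorem}

The comparison principle of~\cite{CIL} is stated on domains, but it passes to $M$. If $u-v$ had a maximum $m>0$, then in a unit coordinate ball around a maximum point the function $u-m+\eps(\frac12-|x|^2)$ would violate it for small $\eps$. By \eqref{bellman}, written in a local quaternionic orthonormal frame, $u\mapsto\G_F(\Hs u)$ is an operator of the above type.

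\begin{lemma}\label{smoothing}
A viscosity solution $v$ of $\G_F(\Hs v)=\theta$ is a uniform limit of smooth functions $v_j$ such that $\G_F(\Hs v_j)\geqslant\theta-o(1)$ uniformly.
\end{lemma}

\begin{proof}
We use N.~Krylov's method of shaking the coefficients~\cite{Kr}. Put $\mathcal B[u]=\G_F(\Hs u)+v-\theta$, so that $v$ is the solution of $\mathcal B[u]=u$. Composing the flows of finitely many vector fields that span $TM$, we obtain diffeomorphisms $\Psi_e$, $e\in\mathbb R^N$, such that $\Psi_0=\mathrm{Id}$ and $e\mapsto\Psi_e(x)$ is a submersion near $e=0$ for every $x$. Let $w_\eta$ solve
$$\min_{|e|\leqslant\eta}\ \mathcal B[w_\eta\circ\Psi_e]\circ\Psi_e^{-1}=w_\eta.$$
By Theorem~\ref{standard}(1), $w_\eta\to v$ uniformly as $\eta\to0$. Each $w_\eta\circ\Psi_e$ with $|e|\leqslant\eta$ is a subsolution of $\mathcal B[u]=u$. Average these functions against a smooth probability density supported in $\{|e|<\eta\}$. The average $v_\eta$ is smooth by the submersion property, it tends to $v$, and $\mathcal B[v_\eta]\geqslant v_\eta$ by Theorem~\ref{standard}(2).
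\end{proof}

Let $\phi$ solve \eqref{eq}. Then $\Hs v_j\geqslant k_j-(1+o(1))g$ with $k_j>0$ and $\M(k_j)=F$. Taking $u=(1-\delta)v_j$ with $j$ large, we find for all $\delta\in(0,1)$ and $\eta>0$ a smooth function $u$ with
\begin{equation}\label{approx}
|u-(1-\delta)\phi|\leqslant\eta,\qquad h_u\geqslant\tfrac\delta2\,g,\qquad\M(h_u)\geqslant(1-\delta)F.
\end{equation}

\section{Existence}\label{s:exist}

The compactness that we need comes from the real Monge--Amp\`ere equation, as in Z.~B\l ocki's proof of the uniform estimate~\cite{Bl}.

\begin{lemma}\label{barrier}
Let $A\subset M$ be compact, let $\Lambda>0$, and let $\eta>C\Lambda|A|^{1/4n}$, where $C$ depends only on $(M,I,J,K,g)$. There is a smooth function $\rho$ such that $|\rho|\leqslant\eta$ and $\eta g+\Hs\rho\geqslant0$ on $M$, and $\M(\eta g+\Hs\rho)>\Lambda$ on $A$.
\end{lemma}

\begin{proof}
Take finitely many coordinate balls $B_i$ and a partition of unity with $\zeta_i\in C_c^\infty(B_i)$. Given $\eps>0$, choose smooth functions $G_i>0$ on $\bar B_i$ with $G_i\geqslant1$ on $A\cap\bar B_i$ and $\int G_i\leqslant C(|A|+\eps)$. By~\cite{CNS} there is a smooth convex $\rho_i$ with $\det D^2\rho_i=G_i$ and zero boundary values. Alexandrov's estimate and convexity bound the $C^1$ norm of $\rho_i$ on $\operatorname{supp}\zeta_i$ by $C(|A|+\eps)^{1/4n}$.

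Put $\rho=(2\Lambda/c)\sum\zeta_i\rho_i$, with $c$ as in \eqref{convex}. For small $\eps$ we have $|\rho|\leqslant\eta$ and $\eta g+\Hs\rho\geqslant(2\Lambda/c)\sum\zeta_i\Hs\rho_i$. Now use \eqref{convex} and the concavity of $\M$.
\end{proof}

\begin{lemma}\label{level}
Let $w$ be continuous and $\delta,\Lambda>0$. Suppose that, for every smooth $\chi$, we have $\M(\delta g+\Hs\chi)\leqslant\Lambda$ at each minimum of $w-\chi$ at which $\delta g+\Hs\chi\geqslant0$. Then
$$|\{w\leqslant\min w+\delta\}|\geqslant c\,(\delta/\Lambda)^{4n}.$$
\end{lemma}

\begin{proof}
Otherwise apply Lemma~\ref{barrier} to this set with $\eta=\delta/2$. The minimum of $w-\rho$ is attained in the set, which contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{existence}
Equation \eqref{MA} has a viscosity solution for some constant $b$.
\end{proposition}

\begin{proof}
Put $F_0=e^{f/n}$ and let $u_\beta$ solve $\G_{F_0}(\Hs u_\beta)=\beta u_\beta$. Comparison with constants shows that the function $a_\beta=-\beta u_\beta$ takes values in $[\min F_0,\max F_0]$. Let $v_\beta=u_\beta-\max u_\beta$. Lemma~\ref{smoothing} gives $\Delta v_\beta\geqslant-C$, so the $v_\beta$ form a relatively compact family in $L^1$. Lemma~\ref{level} applies to $v_\beta$ with $\delta=\min F_0$ and $\Lambda=\max F_0$. Together with the $L^1$ bound, it gives $|v_\beta|\leqslant C$. Along a sequence $\beta\to0$, therefore, $v_\beta$ converges in $L^1$ and $a_\beta$ converges uniformly to a constant $a>0$.

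We claim that $v_\beta$ converges uniformly. Fix $\delta\in(0,1)$ and take $\beta,\beta'$ far along the sequence. Lemma~\ref{smoothing} provides a smooth $\psi$ with
$$|\psi-v_{\beta'}|\leqslant\delta,\qquad a_\beta g+(1-\delta)\Hs\psi\geqslant\tfrac12a\delta\,g.$$
So Lemma~\ref{level} applies to $w=v_\beta-(1-\delta)\psi$ with $a\delta/2$ in place of $\delta$. Thus $w\leqslant\min w+C\delta$ on a set of volume at least $c\delta^{4n}$. By the $L^1$ convergence, this set contains a point where $|v_\beta-v_{\beta'}|\leqslant\delta$. It follows that $\min w\geqslant-C\delta$, hence $v_\beta\geqslant v_{\beta'}-C\delta$. The claim follows by symmetry.

The limit $v$ is a viscosity solution of $\G_{F_0}(\Hs v)=-a$. Hence $\phi=v/a$ solves \eqref{eq} with $F=F_0/a$.
\end{proof}

\section{Smooth solutions of small oscillation}\label{s:small}

For an admissible function $\psi$ we write
$$h=h_\psi,\qquad\lambda=\tr_gh,\qquad\tau=\tr_hg,\qquad L=\tr_h\nabla^2,\qquad G=\log{\det}_gh.$$

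\begin{lemma}\label{laplace}
There is a constant $C_0\geqslant1$, depending only on $(M,I,J,K,g)$, such that $L\lambda\geqslant\Delta G-C_0\tau\lambda$ wherever $\lambda\geqslant1$.
\end{lemma}

\begin{proof}
Let $(X_i)$ be an $h$-orthonormal basis and $(Y_k)$ a $g$-orthonormal basis at the given point. Put $Q=\sum_k|\nabla_{Y_k}h|_h^2$. Note that $\sum_i|X_i|_g^2=\tau$ and $\tau\lambda\geqslant1$. Differentiating $G$ twice gives
$$\sum_k\tr_h\nabla^2_{Y_k,Y_k}h\geqslant\Delta G+Q-C.$$
We apply \eqref{second} to $h-g$ and sum over $X=X_i$ and $Y=Y_k$. This yields
$$\tr_g(Lh)\geqslant\Delta G+Q-C\tau\lambda.$$
Next we polarise \eqref{first}. For $g$-unit vectors $Y,Y'$ we get
$$2(\nabla_{X_i}h)(Y,Y')=\sum_q\Big((\nabla_{qY}h)(qY',X_i)+(\nabla_{qY'}h)(qY,X_i)\Big)+O(|X_i|_g).$$
Therefore $|\nabla_{X_i}h|_g\leqslant C\sqrt{Q\lambda}+C|X_i|_g$, and
\begin{align*}
L\lambda&=\tr_g(Lh)+2\sum_i\langle\nabla_{X_i}g^{-1},\nabla_{X_i}h\rangle+\langle Lg^{-1},h\rangle\\
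&\geqslant\Delta G+Q-C\sqrt{Q\tau\lambda}-C\tau\lambda\ \geqslant\ \Delta G-C_0\tau\lambda.\qedhere
\end{align*}
\end{proof}

The following alternative is our main tool. It is essential that the threshold $\kappa$ depends on $u$ only through the lower bound for $h_u$.

\begin{proposition}\label{alternative}
Let $u$ and $F'>0$ be smooth functions with $h_u\geqslant\frac\delta2g$ and $\M(h_u)\geqslant F'$, where $\delta>0$, and put $\kappa=\delta/(8C_0)$. Let $B'\Subset B$ be coordinate balls and let $\eta>0$. There is an admissible function $\psi$ with
$$\M(h_\psi)\geqslant F'\ \text{ and }\ 0\leqslant\psi-u\leqslant\kappa\ \text{ on }M,\qquad\psi-u\leqslant\eta\ \text{ on }M\setminus B,$$
for which at least one of the following holds:
\begin{enumerate}
\item[(a)] $\M(h_\psi)=F'$ on $B'$;
\item[(b)] $\max(\psi-u)=\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose smooth functions $\chi,\zeta:M\to[0,1]$ such that $\chi=0$ on $B'$, $\operatorname{supp}\zeta\subset B$, and $\zeta=1$ wherever $\chi<1$. Fix $\beta$ so large that
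\begin{equation}\label{beta}
e^{\beta\eta}\min F'>\max\tr_g(h_u+\kappa\Hs\zeta).
\end{equation}
For $s\in[0,1]$ consider the equation
\begin{equation}\label{path}
\M(h_\psi)=\M(h_u)^{1-s}\,(F')^s\,e^{\beta\chi(\psi-u)}.
\end{equation}
The exponential factor is a localised version of R.~Berman's penalisation~\cite{Be}. At $s=0$ we have the solution $\psi_0=u$. The linearisation of the logarithm of \eqref{path} is $\frac1{4n}L-\beta\chi$, which is invertible by the strong maximum principle. So there is a smooth path of admissible solutions $\psi_s$, which we follow as long as $\psi_s-u\leqslant\kappa$. Since
$$\big(\tfrac1{4n}L-\beta\chi\big)\dot\psi_s=\log\big(F'/\M(h_u)\big)\leqslant0,$$
the path is nondecreasing. Hence $t:=\psi_s-u$ takes values in $[0,\kappa]$, and $\M(h_{\psi_s})\geqslant F'$.

Suppose that $t-\eta-\kappa\zeta$ has a positive maximum. At a maximum point $\zeta<1$, so $\chi=1$ there. Moreover $t>\eta$ and $h\leqslant h_u+\kappa\Hs\zeta$ at that point. This contradicts \eqref{path} and \eqref{beta}. Thus $t\leqslant\eta$ outside $B$.

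It remains to prove estimates independent of $s$. The constants $C$ may now depend on all the other data. As in~\cite{GV}, we look at a maximum point $x_0$ of the quotient $\lambda/(\kappa+t)$. Then $\lambda\leqslant2\lambda(x_0)$ on $M$, and we may assume $\lambda(x_0)\geqslant1$. As $\Delta\psi_s=\lambda-4n$, linear elliptic estimates give $|d\psi_s|\leqslant C\lambda(x_0)$. So \eqref{path} gives $\Delta G\geqslant-C\lambda(x_0)$. We also have $Lt=4n-\tr_hh_u\leqslant4n-\delta\tau/2$. By Lemma~\ref{laplace}, at $x_0$,
$$-C-C_0\tau\leqslant\frac{L\lambda}{\lambda}\leqslant\frac{Lt}{\kappa+t}\leqslant\frac{4n}\kappa-\frac{\delta\tau}{4\kappa}=\frac{4n}\kappa-2C_0\tau.$$
Thus $\tau(x_0)\leqslant C$. Since $|G|\leqslant C$, we get $\lambda(x_0)\leqslant C$, and then $C^{-1}g\leqslant h\leqslant Cg$ on $M$.

In a chart the equation is $\log\det\big(S(x)+T(D^2\psi_s,x)\big)=\tilde G(x)$, where $S=g$ and $T(N,x)=N^\HH$. The data $S,T,\tilde G$ are uniformly Lipschitz in $x$. The linear map $T(\cdot,x)$ sends $N\geqslant0$ to a nonnegative matrix of comparable norm, and $S+T$ stays in a compact set of positive definite matrices. Under these conditions, \cite[Theorem 1.2]{TWWY} bounds $\psi_s$ in $C^{2,\alpha}$, and Schauder theory bounds all higher derivatives. So the path continues until either $s=1$, which gives (a), or $\max t=\kappa$, which gives (b).
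\end{proof}

\section{The Monge--Amp\`ere measure}\label{s:measure}

From now on $\phi$ is any viscosity solution of \eqref{eq}. We first show that, locally, $\phi$ is a limit of smooth solutions of nearby equations.

\begin{proposition}\label{local}
Every point of $M$ lies in a ball $B'$ with the following property: there are admissible functions $\psi_\delta$, converging uniformly to $\phi$ on $M$ as $\delta\to0$, such that $\M(h_{\psi_\delta})=(1-\delta)F$ on $B'$.
\end{proposition}

\begin{proof}
Let $B$ be a ball of radius $r$ around the point, and let $B'$ be the concentric ball of half that radius. Apply Proposition~\ref{alternative} to the function $u$ of \eqref{approx}, with $F'=(1-\delta)F$. There is a constant $C_1$, independent of $\delta$ and $r$, such that $\M(h_\psi+C_1\delta\,\Hs|x|^2)>F$ on $B$. By \eqref{super}, the maximum of $\psi+C_1\delta|x|^2-\phi$ over $\bar B$ is attained on $\6B$, where $\psi\leqslant u+\eta$. Consequently
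$$\psi-u\leqslant\delta\osc_B\phi+C_1\delta r^2+3\eta\quad\text{on }M.$$
Choose $r$ so that $\osc_B\phi+C_1r^2<1/(16C_0)$, and then $\eta<\kappa/6$. This excludes (b), so (a) holds. Finally $|\psi-\phi|\leqslant C\delta$.
\end{proof}

We also need an estimate of Chern--Levine--Nirenberg type, with its dependence on the scale made explicit.

\begin{lemma}\label{CLN}
Let $\psi,\psi'$ be admissible, with $|\psi-\psi'|\leqslant\eps r^2$ on a ball $B_r$, $r\leqslant1$. Put $m=(1+\eps)^n\int_{B_r}(\Omega+\Omega_\psi)^n$. Then, for all $\zeta\in C_c^\infty(B_{r/2})$,
$$\int_{B_{r/2}}(\Omega+\Omega_{\psi'})^n\leqslant Cm,\qquad\Big|\int\zeta\,(\Omega_{\psi'}^n-\Omega_\psi^n)\Big|\leqslant C\eps r^2\|\zeta\|_{C^2}\,m.$$
\end{lemma}

\begin{proof}
Fix a function $\rho$ on the chart with $\Hs\rho\geqslant g$. The forms $\alpha=\6\6_J(\rho+\psi)$ and $\alpha'=\6\6_J(\rho+\psi')$ are positive and are annihilated by $\6$ and $\6_J$. Let $T=\alpha^i\wedge(\alpha')^j$. By positivity, $|T|$ is comparable to $T\wedge\Omega^{n-i-j}/\Omega^n$. For a form $\gamma$ with compact support in $B_r$, integration by parts gives
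$$\Big|\int(\alpha'-\alpha)\wedge T\wedge\gamma\Big|=\Big|\int\6\6_J\big((\psi'-\psi)T\big)\wedge\gamma\Big|\leqslant C\eps r^2\|\gamma\|_{C^2}\int_{\operatorname{supp}\gamma}|T|\,dV_g.$$
Take for $\gamma$ a cut-off function at scale $r$ times $\Omega^{n-i-j-1}$. Induction on $j$, on a shrinking sequence of balls, yields $\int_{B_{r/2}}|T|\,dV_g\leqslant Cm$ for all $i+j\leqslant n$. This implies the first inequality. For the second, note that $\Omega_{\psi'}^n-\Omega_\psi^n$ is a sum of terms $(\alpha'-\alpha)\wedge T\wedge\gamma_0$ with fixed smooth forms $\gamma_0$, and take $\gamma=\zeta\gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
By \eqref{approx}, there are admissible functions $u_j$ converging uniformly to $\phi$. Consider any such sequence. Lemma~\ref{CLN}, with $\psi=0$ and $r$ fixed, gives
\begin{equation}\label{mass}
\int_M(\Omega+\Omega_{u_j})^n\leqslant C.
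\end{equation}
The Lemma then shows that $\Omega_{u_j}^n$ has a weak limit which does not depend on the sequence. The sequences of Proposition~\ref{local} identify this limit as $F^n\Omega^n$ near every point.
\end{proof}

\section{Uniqueness}\label{s:unique}

For the complex equation on Hermitian manifolds, the corresponding statement is due to S.~Ko\l odziej and N.~C.~Nguyen~\cite{KN}. Our argument uses a logarithmic gradient estimate in the style of J.~Moser.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Existence is Proposition~\ref{existence}. Let $(\phi,b)$ and $(\phi',b')$ be two solutions, and put $F=e^{(f+b)/n}$. If $b'>b$, then \eqref{approx}, applied to $\phi'$, gives an admissible $u'$ with $\M(h_{u'})>F$. This contradicts \eqref{super} at a minimum of $\phi-u'$. By symmetry $b=b'$.

Add a constant to $\phi'$ so that $\min(\phi-\phi')=0$, and put $A=\{\phi=\phi'\}$. By \eqref{approx} there are admissible functions $u_j\to\phi$ and $u_j'\to\phi'$ such that $\M(h_{u_j})$ and $\M(h_{u'_j})$ are at least $F_j:=(1-1/j)F$.

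We first show that $|A|>0$. Otherwise Lemma~\ref{barrier} gives $\rho$ with $h_\rho\geqslant0$ and $\M(h_\rho)>F+1$ on a neighbourhood $U$ of $A$. Fix a small $t>0$ and let $\chi=(1-t)u_j'+t\rho$. For large $j$, the minimum of $\phi-\chi$ lies in $U$, and $\M(h_\chi)>F$ on $U$ by concavity. This contradicts \eqref{super}.

Now fix $\eta\in(0,\frac12)$. For large $j$ we have $v_j:=u_j-u_j'+\eta\geqslant\eta/2$. Put $V=\log v_j$ and $h=h_{u_j}$. Then
$$\frac1{4n}\int|dV|_h^2\,\Omega_{u_j}^n=\int v_j^{-1}\big(\Omega_{u_j}^n-\Omega_{u_j'}\wedge\Omega_{u_j}^{n-1}\big)-\int\6\6_JV\wedge\Omega_{u_j}^{n-1}.$$
The inequality of means gives $\Omega_{u_j'}\wedge\Omega_{u_j}^{n-1}\geqslant F_j^n\Omega^n$. So the first integral on the right is at most $\frac2\eta\int(\Omega_{u_j}^n-F_j^n\Omega^n)$, which tends to zero by Section~\ref{s:measure}.

In the second integral we move both derivatives off $V$. Since $\6\Omega_{u_j}=\6\Omega$ and $\6_J\Omega_{u_j}=\6_J\Omega$, the result involves only $V$, powers of $\Omega_{u_j}$ and fixed smooth forms. By \eqref{mass} it is bounded by $C|\log\eta|$, with $C$ independent of $\eta$. As $|dV|_g^2\leqslant(\tr_gh)\,|dV|_h^2$ and $\M(h)\geqslant c$, the Cauchy--Schwarz inequality and \eqref{mass} give
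$$\limsup_{j\to\infty}\int_M|dV|_g\,dV_g\leqslant C|\log\eta|^{1/2}.$$
By the Poincar\'e inequality, the function $\log(\phi-\phi'+\eta)/\log\eta$ is within $C|\log\eta|^{-1/2}$ of a constant in $L^1$. As $\eta\to0$ it converges boundedly to the characteristic function of $A$, which is therefore constant almost everywhere. Since $A$ is closed and $|A|>0$, we conclude that $A=M$.
\end{proof}

\section{Partial regularity}\label{s:reg}

Call a point \textsl{regular} if $\phi$ is smooth near it, and let $S$ be the closed set of all other points. At a regular point $\G_F(\Hs\phi)=-1$, so $h_\phi>0$ and \eqref{eq} holds classically. We shall use O.~Savin's theorem on small perturbation solutions.

\begin{theorem}\cite{Sa}\label{savin}
Let $H(x,N)$ be defined for $x\in B_1$ and symmetric matrices $N$, nondecreasing in $N$, with $H(x,0)=0$. Suppose that $H$ is uniformly elliptic and bounded in $C^2$ for $|N|\leqslant1$. There is $c>0$, depending only on these bounds and on the dimension, such that every viscosity solution of $H(x,D^2v)=0$ with $|v|\leqslant c$ is of class $C^{2,\alpha}$ in $B_{1/2}$.
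\end{theorem}

For a continuous function $w$ on a closed ball, let $\Gamma(w)$ be the set where $w$ agrees with its convex envelope $\hat w$.

\begin{lemma}\label{contact}
Let $\psi$ be smooth on a closed coordinate ball. Then almost every point of $\Gamma(\phi-\psi)$ is regular.
\end{lemma}

\begin{proof}
Put $w=\phi-\psi$ and $\Gamma=\Gamma(w)$. By the theorems of Lebesgue and Alexandrov, almost every point of $\Gamma$ is a density point at which $\hat w$ has a second order expansion. Take such a point as the origin. Let $P$ be the quadratic Taylor polynomial of $\psi+\hat w$, and let $v=\phi-P$. Then $v\geqslant-o(|x|^2)$ near the origin, $v\leqslant o(|x|^2)$ on $\Gamma$, and $\Delta v\geqslant-C$.

Fix $\sigma\in(0,1)$. The local maximum principle~\cite[Theorem 9.20]{GT}, applied to admissible approximations of $\phi$, gives
$$v(y)\leqslant C(\sigma s)^{-4n}\int_{B_{\sigma s}(y)}v_+\,dx+C\sigma^2s^2.$$
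Let $m(s)=s^{-2}\sup_{B_s}v_+$. As $s\to0$ we obtain
$$m(s)\leqslant C\sigma^{-4n}\frac{|B_{2s}\setminus\Gamma|}{|B_{2s}|}\,m(2s)+o(1)+C\sigma^2\leqslant\tfrac12m(2s)+o(1)+C\sigma^2.$$
Hence $\limsup m(s)\leqslant2C\sigma^2$. Since $\sigma$ is arbitrary, $\phi=P+o(|x|^2)$. Testing with $P\pm\eps|x|^2$ shows that $\G_F(\Hs P)=-1$ at the origin.

Write $P=\ell+P_0$ with $\ell$ affine and $P_0$ homogeneous of degree two. The functions $\phi_s(x)=s^{-2}(\phi-\ell)(sx)$ converge uniformly to $P_0$ on $\bar B_1$. They solve equations $E_s(x,D^2\phi_s)=0$ which depend smoothly on $s$ up to $s=0$, and $E_0(D^2P_0)=0$. The derivative of $E_0$ at $D^2P_0$ is positive definite. So the implicit function theorem for the Dirichlet problem gives classical solutions $P_s$ of $E_s=0$ with $P_s\to P_0$ in $C^{4,\alpha}(\bar B_1)$. For small $s$, Theorem~\ref{savin} applies to $\phi_s-P_s$, with $H(x,N)=E_s(x,D^2P_s+N)$. Thus $\phi$ is $C^{2,\alpha}$ near the origin, and smooth by Schauder theory.
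\end{proof}

Paraboloids cannot be used to produce contact points in the usual way, because \eqref{super} says nothing about test functions that are not admissible. Case (b) of Proposition~\ref{alternative} supplies a substitute.

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Let $u_j\to\phi$ be admissible. By \eqref{mass} we may assume that $(\Omega+\Omega_{u_j})^n$ converges weakly to a finite measure $\nu$. For almost every $x_0$ there is a number $\Lambda$ such that the balls $B_r=B_r(x_0)$ satisfy
\begin{equation}\label{density}
\nu(\bar B_r)\leqslant\Lambda r^{4n}\quad\text{for all small }r.
\end{equation}
We show that the regular set has positive lower density at each such point. The Lebesgue density theorem then gives $|S|=0$.

Let $\eps\in(0,\frac12)$ be a constant, to be fixed in terms of $\Lambda$. For small $r$ put
$$\delta=\eps r^2,\qquad\kappa=\delta/(8C_0).$$
Take a function as in \eqref{approx} with $\eta=\kappa/16$, add the constant $\delta\phi(x_0)$ to it, and call the result $u$. Since $\phi$ is continuous, for small $r$ we have
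$$|u-\phi|\leqslant\delta\osc_{B_r}\phi+\kappa/16\leqslant\kappa/8\quad\text{on }\bar B_r.$$
Let $\psi$ be given by Proposition~\ref{alternative} for $F'=F/2$, $B=B_r$, $B'=B_{r/2}$ and $\eta=\kappa/8$. Then $|\psi-u_j|\leqslant\eps r^2$ on $B_r$ for large $j$.

Suppose that (a) holds. Apply Lemma~\ref{CLN} to the pair $(u_j,\psi)$, with a nonnegative bump function $\zeta$ at scale $r$, and let $j\to\infty$. Using Theorem~\ref{main}(2) and \eqref{density}, we find
$$c\,r^{4n}\leqslant\int\zeta\,\big(F^n-(F/2)^n\big)\,dV_g\leqslant C\eps\Lambda r^{4n}.$$
We fix $\eps$ so small that this is impossible. Then (b) holds for all small $r$, and the maximum of $\psi-u$ is attained in $B_r$. So $w=\phi-\psi$ satisfies
$$\min_{B_r}w\leqslant-\tfrac78\kappa,\qquad\min_{\6B_r}w\geqslant-\tfrac14\kappa.$$

For small $r$, Proposition~\ref{local} gives admissible functions $\phi_j\to\phi$ with $\M(h_{\phi_j})\leqslant F$ on $\bar B_r$. Put $w_j=\phi_j-\psi$. For large $j$, every covector of length at most $\kappa/(4r)$ is the differential of $w_j$ at some point of $\Gamma(w_j)\cap B_r$. At such a point $D^2w_j\geqslant0$ and $\Hs w_j=h_{\phi_j}-h_\psi\leqslant h_{\phi_j}$, so $\det D^2w_j\leqslant C$ by \eqref{convex}. The area formula gives
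$$|\Gamma(w_j)|\geqslant c\,(\kappa/r)^{4n}\geqslant c\,(\eps r)^{4n}.$$
Since $w_j\to w$ uniformly, the convex envelopes converge uniformly too. So a point lying in infinitely many of the sets $\Gamma(w_j)$ lies in $\Gamma(w)$, and $|\Gamma(w)|\geqslant c\,(\eps r)^{4n}$. By Lemma~\ref{contact}, $|B_r\setminus S|\geqslant c\,(\eps r)^{4n}$ for all small $r$, as required.
\end{proof}

\section{Balanced HKT metrics}\label{s:bal}

By Verbitsky~\cite{V07}, a compact HKT manifold with holomorphically trivial canonical bundle is an $SL(n,\HH)$-manifold. Let $\Phi$ be a positive parallel $(2n,0)$-form on it. Stokes's theorem gives $\int_M\Omega_u^n\wedge\bar\Phi=\int_M\Omega^n\wedge\bar\Phi$ for all $u$. By Theorem~\ref{main}(2), the constant $b$ is therefore the one predicted in~\cite{AV}:
$$e^b\int_Me^f\,\Omega^n\wedge\bar\Phi=\int_M\Omega^n\wedge\bar\Phi.$$

\begin{proof}[Proof of Corollary~\ref{balanced}]
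An HKT metric is balanced exactly when the $n$th power of its form is parallel for the Obata connection~\cite{V09}. So the first assertion is Theorem~\ref{main} with $e^f\Omega^n=\Phi$.

For the second, we may assume that $U$ is open. Take $\zeta\in C_c^\infty(M\setminus S)$ equal to $1$ near $M\setminus U$. For small $t>0$, the function $\phi_1=\phi+t(2\zeta-1)$ is admissible on $M\setminus S$. Choose an admissible $u$ on $M$ with $|u-\phi|<t/2$, and let $\psi$ be a regularised maximum of $u$ and $\phi_1$ which agrees with their maximum wherever $|u-\phi_1|\geqslant t/4$. Then $\psi=u$ near $S$, and $\psi=\phi+t$ near $M\setminus U$. So $\psi$ is admissible on $M$, and $\Omega_\psi$ is the desired metric.
\end{proof}

\section{Examples}\label{s:ex}

Lejmi and Weber~\cite{LW} proved that a compact $SL(2,\HH)$-manifold is HKT exactly when its non-HKT-ness degrees $\Delta^p$ vanish, that is, when every $\6$-closed $\6_J$-exact $(p,0)$-form is $\6\6_J$-exact. They also proved that its quaternionic Fr\"olicher spectral sequence degenerates at the first page, and asked whether this can fail for $n>2$.

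\begin{theorem}\label{examples}
For every $n\geqslant3$ there exist
\begin{enumerate}
\item a compact $SL(n,\HH)$-manifold with $\Delta^p=0$ for all $p$ which has no HKT metric;
\item a compact $SL(n,\HH)$-manifold whose quaternionic Fr\"olicher spectral sequence does not degenerate at the first page.
\end{enumerate}
\end{theorem}

Both examples belong to one family. It is modelled on Nakamura's threefold, whose cohomology is known to depend on the lattice~\cite{AK}. Let $\mu=3+2\sqrt2$ and
$$\Lambda=\{(a+\sqrt2\,a',\,a-\sqrt2\,a')\ :\ a,a'\in\mathbb Z^4\}\subset\HH^2.$$
We use coordinates $(x,y_+,y_-)$ on $\HH\times(\HH^2/\Lambda)$, where $x$ has real components $x_0,\dots,x_3$. For $\ell>0$, let $M_\ell$ be the quotient by the unit translations in $x_1,x_2,x_3$ and by
$$\gamma(x,y_+,y_-)=(x+\ell^{-1}\log\mu,\ \mu y_+,\ \mu^{-1}y_-).$$
This is a $T^8$-bundle over $T^4$. Its Obata holonomy is generated by $\operatorname{diag}(1,\mu,\mu^{-1})\in SL(3,\HH)$.

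No $M_\ell$ carries an HKT metric $g$. Indeed, apply \eqref{first} to the lift of $g$, with constant vectors $X$ and $Y$, where $Y\neq0$ points in the $y_+$-direction. The right side integrates to zero over each fibre. So the fibre average of $g(Y,Y)$ is a positive constant, whereas $\gamma$ rescales it by $\mu^2$.

To compute cohomology, write $\6=\sum e^a\wedge D_{0a}$ and $\6_J=\sum e^a\wedge D_{1a}$ in the constant frame. For each of the three quaternionic variables, the corresponding $2\times2$ block of $(D_{ia})$ has as its determinant a non-zero multiple of the Laplacian in that variable. Suppose that this Laplacian is invertible on a direct summand of the complex. Inverting the block and contracting with the two vectors $e_a$ gives $\gamma$-invariant operators $k_0,k_1$ with
$$\{\6,k_0\}=\{\6_J,k_1\}=1,\qquad\{\6,k_1\}=\{\6_J,k_0\}=0.$$
In such a summand, every form $\alpha$ with $\6\alpha=\6_J\alpha=0$ equals $\6\6_J(k_1k_0\alpha)$.

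This applies, with the variable $y_+$, to the forms of fibre average zero. For a non-zero vector $(\xi_+,\xi_-)$ of the lattice dual to $\Lambda$ satisfies $|\xi_+|\,|\xi_-|\geqslant c$, so that division by $|\xi_+|^2$ preserves smoothness.

The fibrewise constant forms are Fourier series in the forms $e^\zeta\alpha$. Here $\alpha$ is a constant form with $\gamma^*\alpha=\mu^k\alpha$, $|k|\leqslant2$, and
$$\zeta=\sqrt{-1}\,\xi\cdot x-k\ell x_0,\qquad\xi\in\frac{2\pi\ell}{\log\mu}\,\mathbb Z\times(2\pi\mathbb Z)^3.$$
On such a form the Laplacian in $x$ has the eigenvalue
\begin{equation}\label{eigen}
k^2\ell^2-|\xi|^2-2\sqrt{-1}\,k\ell\,\xi_0.
\end{equation}

\subsection{Example 1}
Let $\ell=1$. Then \eqref{eigen} vanishes only for $k=0$ and $\xi=0$. Both differentials are zero on this summand, and the Laplacian in $x$ is invertible on the remaining fibrewise constant forms. Hence every $\6$-closed $\6_J$-exact form on $M_1$ is $\6\6_J$-exact.

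\subsection{Example 2}
Let $\ell=2\pi$, $k=1$ and $\zeta=-2\pi(x_0\pm\sqrt{-1}\,x_1)$, with the sign that makes $\zeta$ antiholomorphic for $I$. Then $\6\zeta=0$ and $\6_J\zeta\neq0$. The forms $e^\zeta\alpha$ with $\gamma^*\alpha=\mu\alpha$ make up a direct summand on which $\6=0$ and $\6_J\neq0$. So $\6_J$ acts non-trivially on $H^{*,0}_\6(M_{2\pi})$, which means that $E_1\neq E_2$.

\medskip
This proves Theorem~\ref{examples} for $n=3$. For $n>3$, take the product with copies of $\HH/\mathbb Z^4$. Each new Fourier mode has an invertible Laplacian in one of the new variables, so the same arguments apply.

\end{document}
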